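\documentclass{amsart}
\usepackage{amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{thm}{subsection}
\numberwithin{equation}{subsection}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\One}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}

\title{The Markoff spectrum of an arbitrary number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Conway's topograph, and its analogues for other arithmetic Coxeter groups, bound the minima of binary forms over a handful of rings. We study minima over the ring of integers of an arbitrary number field, of root discriminant $\delta$. The Markoff spectrum lies in $[0,\delta]$ by Minkowski's theorem. We prove that it contains the whole interval $[0,\kappa\delta]$, where $\kappa>0$ is absolute and does not even depend on the degree. The Hurwitz constant of every number field is therefore comparable to $\delta$. For imaginary quadratic fields of large discriminant $-d$, it lies between $\sqrt{d/12.37}$ and $\sqrt{d/8}$. In place of Conway's tree we use a tree of lattices, pruned with the help of a spectral gap.
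\end{abstract}

\maketitle

\section{Minima of binary forms}

Let $Q(x,y)=ax^2+bxy+cy^2$ be a real form of discriminant $\Delta>0$, and let $\mu_Q$ be the infimum of $|Q|$ on nonzero integer vectors. The ratios $\mu_Q/\sqrt\Delta$ make up the \emph{Markoff spectrum}. Its largest element is $1/\sqrt5$. At the other end it contains an interval $[0,c]$, known as \emph{Hall's ray} \cite{Hall}.

In \cite{MSW}, Milea, Shelley and Weissman read the bound $1/\sqrt5$ from the river in Conway's topograph \cite{Conway}. They obtain similar bounds for Hermitian forms over the Gaussian and Eisenstein integers, and for their ``diforms'' over $\ZZ[\sqrt2]$ and $\ZZ[\sqrt3]$. Each bound rests on an arithmetic Coxeter group. Such groups fall into finitely many commensurability classes, and \cite{MSW} ends by looking toward rings where none is available. Here we take up the question of minima for all rings of integers at once.

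\subsection{Forms over a number field}

Let $K$ be a number field of degree $n$, with ring of integers $\OO$. Let $d$ be the absolute value of its discriminant, and $\delta=d^{1/n}$ its \emph{root discriminant}. Write $V=K\otimes\RR=\prod_{v\mid\infty}K_v$ and $n_v=[K_v:\RR]$. For $x\in V$ put $|x|=\max_v|x_v|$, using the ordinary absolute value on $\RR$ and $\CC$. Every nonzero $q\in\OO$ has $|q|\geq1$. With Lebesgue measure on $V$, the lattice $\OO$ has covolume $2^{-r_2}\sqrt d$, where $r_2$ counts the complex places. Hence
\begin{equation}\label{ball}
(2Y)^n\delta^{-n/2}\ \leq\ \frac{\vol\{x:|x|\leq Y\}}{\covol(\OO)}\ \leq\ (3Y)^n\delta^{-n/2}.
\end{equation}

We study the following objects.
\begin{itemize}
\item A pair $\ell_1,\ell_2$ of $V$-linear forms on $V^2$, of determinant $1$, has \emph{minimum} $\inf|\ell_1(z)|\,|\ell_2(z)|$, taken over nonzero $z\in\OO^2$. The \emph{Markoff spectrum} $\MM_K$ is the set of these minima.
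\item A point $\xi\in V\setminus K$ has \emph{approximation constant} $\liminf|q|\,|q\xi-p|$, taken over $p,q\in\OO$ with $|q|\to\infty$. The \emph{Hurwitz constant} $h_K$ is the supremum of these constants.
\end{itemize}
When $K=\QQ$ we recover the classical spectrum, and $h_\QQ=1/\sqrt5$. When $K$ is imaginary quadratic, $\MM_K$ is the set of ratios $\mu_Q/\sqrt{|\Delta|}$, where $Q$ is a complex binary quadratic form with $\Delta\neq0$ and $\mu_Q$ is the infimum of $|Q|$ on $\OO^2\setminus\{0\}$.

\subsection{The size of the spectrum}

For imaginary quadratic fields, upper bounds for $h_K$ of order $\sqrt d$ go back to Perron \cite{Perron} and Hofreiter \cite{Hof}. Exact values have been found one field at a time; see \cite{Hines, Vulakh} and Table \ref{known}. Hines \cite{Hines} constructs circles of badly approximable numbers from anisotropic Hermitian forms. Parkkonen and Paulin \cite{PP10} prove that the Lagrange spectrum of every imaginary quadratic field contains $[0,0.033]$, extending work of Poitou.

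For general $K$, the analogue of Dirichlet's theorem and the abundance of badly approximable points are treated in \cite{Burger, EGL, KL}. We know of no earlier lower bound that matches the upper bound as the field varies. Our main result gives one, and fills in the interval below it.

\begin{thm}\label{main}
There is an absolute constant $\kappa>0$ such that, for every number field $K$:
\begin{enumerate}
\item[(a)] $\kappa\delta\leq h_K\leq\delta$.
\item[(b)] $[0,\kappa\delta]\subset\MM_K\subset[0,\delta]$.
\item[(c)] Every element of $V$ is a sum of two elements $\xi$ satisfying
\begin{equation}\label{bad}
|q\xi-p|\geq\min\{1,\ 2\kappa\delta/|q|\}\quad\text{for all }p,q\in\OO\text{ with }q\neq0.
\end{equation}
\end{enumerate}
\end{thm}

Part (c) is the counterpart of Hall's theorem on sums of continued fractions with bounded partial quotients.

The upper bounds are classical. By \eqref{ball} and Minkowski's theorem, some nonzero $z\in\OO^2$ has $|\ell_1(z)|,|\ell_2(z)|\leq\sqrt\delta$. Thus $\MM_K\subset[0,\delta]$. Applying this to the forms $Y(q\xi-p)$ and $q/Y$, with $Y\to\infty$, gives $h_K\leq\delta$.

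The lower bounds are proved in Sections 2 and 3. In geometric terms one must find geodesics that avoid a family of horoballs. The construction in \cite{PP10} uses disjoint horoballs, and so stops at an absolute constant. At the scale $\kappa\delta$ the horoballs overlap, but they occupy only a small part of the volume, and that is what we use. Section 4 gives sharper results for imaginary quadratic fields.

Throughout, $C,C_1,C_2,\dots$ denote absolute constants, at least $1$.

\section{A tree of lattices}

Let $G=SL_2(V)$ and $X=G/SL_2(\OO)$, with invariant probability measure $\nu$. We view the points of $X$ as lattices $g\OO^2\subset V^2$. For a vector $z\in V^2$ or a matrix $g\in G$, let $\|\cdot\|$ be the maximum over $v$ of the Euclidean or operator norm. Note that $\|g^{-1}\|=\|g\|$. For $b\in V$ and real $Y>0$, put
\[
u(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad a(Y)=\begin{pmatrix}Y^{1/2}&0\\0&Y^{-1/2}\end{pmatrix}.
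\]
Then $a(Y)u(b)=u(Yb)a(Y)$ and $\|u(b)\|\leq1+|b|$. As in Dani's correspondence \cite{Dani}, the lattice $a(Y)u(\xi)\OO^2$ consists of the vectors
\begin{equation}\label{vectors}
\big(Y^{1/2}(q\xi-p),\ Y^{-1/2}q\big),\qquad p,q\in\OO.
\end{equation}

\subsection{Averages}

We need two known facts. The first is Siegel's mean value theorem, in Weil's form for number fields \cite{Weil}. For a Borel function $f\geq0$ on $V^2$,
\begin{equation}\label{siegel}
\int_X\ \sum_{0\neq z\in x}f(z)\,d\nu(x)=\frac1{\covol(\OO^2)}\int_{V^2}f.
\end{equation}
Call a vector of $g\OO^2$ \emph{unimodular} if it lies in $g\,SL_2(\OO)\,e_1$, where $e_1=(1,0)$. If the sum is restricted to unimodular vectors, the right side is divided by $\zeta_K(2)$. We have $\zeta_K(2)\leq\zeta(2)^n\leq2^n$.

The second fact is a spectral gap. For $g\in G$, let $A_gf(x)$ be the average of $f(k_1gk_2x)$ over $k_1,k_2$ in the standard maximal compact subgroup of $G$. On functions of mean zero in $L^2(X)$,
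\begin{equation}\label{gap}
\|A_g\|\leq\prod_v C\,\|g_v\|^{-2n_v/5}.
\end{equation}
Indeed, the residual spectrum consists of the constants, and the continuous spectrum is tempered. By Gelbart and Jacquet \cite{GJ}, a cuspidal representation has exponent at most $1/4$ at every place. The corresponding spherical functions of $SL_2(K_v)$ are at most $C(1+\log\|g_v\|)\|g_v\|^{-n_v/2}$ in absolute value, which gives \eqref{gap}.

\subsection{Children}

Identify $V$ with $\RR^n$ using real and imaginary parts. Fix a large integer $R$, to be chosen in a moment. A \emph{digit} is an element $b\in\{0,\dots,R-1\}^n\subset V$. The \emph{children} of $x\in X$ are the lattices $u(b)a(R)x$, one for each digit, counted with multiplicity. Put
\[
\Omega=\{g\in G:\|g\|\leq5/4\}.
\]

\begin{lemma}\label{expand}
One can choose $R$ and $C_1$, both absolute, so that the following holds with $\eta=C_1^{-n}/8$. Let $D,D'\subset X$ be open or finite sets. Suppose that every $x\in D$ has at least $R^n/4$ children in $D'$, and that $\nu(\Omega D')\leq\eta$. Then $\nu(\Omega D)\leq\frac14\nu(\Omega D')$.
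\end{lemma}

\begin{proof}
Let $\mathcal B=\{g:\|g\|\leq4\sqrt R\}$, and let $Af(x)$ be the average of $f(gx)$ over $g\in\mathcal B$. In $SL_2(K_v)$, the set $\|g\|\leq Y$ has Haar measure comparable to $Y^{2n_v}$ when $Y\geq2$. So there are $C_1,C_2$, independent of $R$, such that $\vol(\mathcal B)\leq(C_1R)^n\vol(\Omega)$ and such that, by \eqref{gap}, $A$ has norm at most $(C_2R^{-1/5})^n$ on functions of mean zero. Choose $R$ with $C_2R^{-1/5}\leq1/(16C_1)$. Then this norm is at most $\eta/2$, for every $n$.

Take $x\in D$ and $\omega\in\Omega$, and consider the sets $\Omega\,u(b)a(R)\,\omega^{-1}$ as $b$ ranges over the digits. They lie in $\mathcal B$, because $\|u(b)a(R)\|=\|a(R)u(b/R)\|\leq(1+\sqrt2)\sqrt R$. They are disjoint, because distinct digits have $\|u(b-b')\|\geq(1+\sqrt5)/2>(5/4)^2$. At least $R^n/4$ of them carry $\omega x$ into $\Omega D'$. Thus
\[
A\One_{\Omega D'}\geq C_1^{-n}/4=2\eta\quad\text{on }\Omega D.
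\]
The mean of $\One_{\Omega D'}$ is at most $\eta$. Chebyshev's inequality now gives $\eta^2\,\nu(\Omega D)\leq(\eta/2)^2\,\nu(\Omega D')$.
\end{proof}

\subsection{Pruning}

Kleinbock and Margulis \cite{KM} use mixing to build trees of bounded orbits inside a fixed compact set. We need trees whose quality does not degrade as the space varies. To get them, we discard the lattices with a short vector, then the lattices with too many discarded children, and so on. This is a bootstrap percolation process; compare H\"aggstr\"om's theorem on dense invariant percolation on trees \cite{Hag}.

\begin{lemma}\label{prune}
Let $\kappa_0>0$ satisfy $2(15\kappa_0)^n\leq\eta$, and put $\rho=\sqrt{\kappa_0\delta}$. There is an open set $E\subset X$ with $\nu(\Omega E)\leq2(15\kappa_0)^n$, such that every $x\notin E$ has the following properties.
\begin{enumerate}
\item[(i)] Every nonzero vector of $x$ has norm at least $\rho$.
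\item[(ii)] More than three quarters of the children of $x$ lie outside $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_0$ be the set of lattices with a nonzero vector of norm less than $\rho$. A lattice in $\Omega E_0$ has such a vector of norm less than $5\rho/4$. So \eqref{ball} and \eqref{siegel} give $\nu(\Omega E_0)\leq(15\kappa_0)^n$.

Let $E_{j+1}$ be the union of $E_0$ with the set of lattices having at least $R^n/4$ children in $E_j$. These are open sets, increasing with $j$. If $\nu(\Omega E_j)\leq2(15\kappa_0)^n$, then Lemma \ref{expand} applies and gives
\[
\nu(\Omega E_{j+1})\leq\nu(\Omega E_0)+\tfrac14\nu(\Omega E_j)\leq2(15\kappa_0)^n.
\]
So this bound holds for all $j$, and hence for $E=\bigcup_jE_j$. Property (i) holds since $E_0\subset E$. If at least a quarter of the children of $x$ lie in $E$, then they lie in a single $E_j$, and $x\in E_{j+1}$. This proves (ii).
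\end{proof}

\section{Hall's ray}

The set $E$ is small in $X$. But we must start from lattices $a(T)u(\xi)\OO^2$ with $T$ fixed, and these form a set of measure zero. We first show that most of them lie outside $E$, for a suitable $T$ proportional to $\delta$.

\subsection{Small integers}

Let $N(Y)$ be the number of $q\in\OO$ with $|q|\leq Y$. Subfields can make $N(Y)$ much larger than the volume predicts. The following bound holds in every field.

\begin{lemma}\label{count}
For every integer $M\geq4$, we have $N(\delta/M)-1\leq(CM^{-1/4})^n\,\delta^{n/2}$.
\end{lemma}

\begin{proof}
The left side is zero when $\delta<M$, so suppose $\delta\geq M$. We first show that
\begin{equation}\label{twosided}
\delta^{n/2}\leq N(\delta)\leq N(2\delta)\leq2e^{4\pi n}\delta^{n/2}.
\end{equation}
By \eqref{ball} and averaging, some translate of the set $|x|\leq\delta/2$ contains at least $\delta^{n/2}$ points of $\OO$. Taking differences gives the first inequality.

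For the last, use the Euclidean norm $\|x\|_2^2=\sum_vn_v|x_v|^2$. In this metric $\OO$ has covolume $\delta^{n/2}$, and its dual is the complex conjugate of the inverse different. A nonzero element $y$ of the inverse different has $|\mathrm N_{K/\QQ}\,y|\geq1/d$, so $\delta\|y\|_2\geq\sqrt n$. By packing, at most $(2j+3)^n$ dual vectors have $\delta\|y\|_2<(j+1)\sqrt n$. Poisson summation gives
\[
e^{-4\pi n}N(2\delta)\leq\sum_{q\in\OO}e^{-\pi\|q\|_2^2/\delta^2}
\leq\delta^{n/2}\Big(1+\sum_{j\geq1}(2j+3)^ne^{-\pi nj^2}\Big)\leq2\delta^{n/2}.
\]

Now let $m$ be the number of classes of $\OO/M\OO$ that contain an element with $|q|\leq\delta$. Subtracting elements of the same class shows that $N(Y)\leq m\,N(2Y/M)$ for $Y\leq\delta$. Let $k$ be least with $\delta(2/M)^k<1$. Then $N(\delta)\leq m^k$, and $k\leq2\log\delta/\log(M/2)$. So \eqref{twosided} gives $m\geq(M/2)^{n/4}$.

Choose representatives $r$ of these $m$ classes, with $|r|\leq\delta$. The elements $Mq+r$ with $|q|\leq\delta/M$ are distinct, and have $|Mq+r|\leq2\delta$. Hence $m\,N(\delta/M)\leq N(2\delta)$, and the lemma follows from \eqref{twosided}.
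\end{proof}

\subsection{Roots}

Fix an absolute $M$ with $CM^{-1/4}\leq1/36$, where $C$ is the constant of Lemma \ref{count}. Put $\epsilon=1/(2M)$ and $T=\epsilon\delta$. Let $S$ be the set of $\xi\in V/\OO$ such that
\[
|q\xi-p|>3\quad\text{for all }p,q\in\OO\text{ with }0<|q|\leq2T.
\]
Give $V/\OO$ its Haar probability measure, which is preserved by multiplication by any nonzero $q\in\OO$. By \eqref{ball}, the complement of $S$ has measure at most $(N(2T)-1)\,9^n\delta^{-n/2}\leq1/4$.

Call $\xi\in V$ a \emph{root} if its class lies in $S$ and $a(T)u(\xi)\OO^2\notin E$.

\begin{lemma}\label{roots}
If $\kappa_0$ is a sufficiently small absolute constant, the roots have measure at least $5/8$ in $V/\OO$.
\end{lemma}

\begin{proof}
Let $S'$ be the set of $\xi\in S$ with $a(T)u(\xi)\OO^2\in E$, and let $\sigma$ be its measure. We thicken these lattices into a subset of $\Omega E$, and bound the overlap.

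The fiber of the covering $G/u(\OO)\to X$ over a lattice $x$ is identified with the set of unimodular vectors of $x$, by $g\mapsto ge_1$. The fibers of the map $G/u(\OO)\to V^2$, $g\mapsto ge_1$, are copies of $V/\OO$. By the unimodular form of \eqref{siegel}, $\nu$ lifts to the measure $dz\,d\xi/(\zeta_K(2)\covol(\OO^2))$ on $G/u(\OO)$.

Let $Z$ be the set of $z\in V^2$ with $\frac45\sqrt T\leq\|z_v\|\leq\frac54\sqrt T$ for all $v$. Then $\vol(Z)\geq T^n$, while $\covol(\OO^2)\leq\delta^n$. For $z\in Z$, choose $\omega_z\in\Omega$ measurably with $\omega_z(\sqrt T,0)=z$. The set
\[
W=\{\omega_z\,a(T)u(\xi):z\in Z,\ \xi\in S'\}\subset G/u(\OO)
\]
has measure at least $(\epsilon/2)^n\sigma$, and its image in $X$ lies in $\Omega E$.

Consider the points of $W$ above one lattice $x=\omega_za(T)u(\xi)\OO^2$, with $\xi\in S'$. Each is determined by a vector $z'\in x\cap Z$. The vector $\omega_z^{-1}z'$ has the form \eqref{vectors} with $Y=T$, and has norm at most $2\sqrt T$. So $|q\xi-p|\leq2$ and $|q|\leq2T$. As $\xi\in S$, this forces $q=0$ and $|p|\leq2$. Distinct elements of $\OO$ are at distance at least $1$, so there are at most $5^n$ such $p$. Therefore
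\[
(\epsilon/2)^n\sigma\leq5^n\nu(\Omega E),\qquad\text{and so}\qquad\sigma\leq2(150\kappa_0/\epsilon)^n.
\]
A small absolute $\kappa_0$ makes this at most $1/8$, and also meets the hypothesis of Lemma \ref{prune}, for every $n$.
\end{proof}

We fix such a $\kappa_0$ from now on.

\subsection{Branches}

Put $T_j=TR^j$. Given a root $\beta_0$ and digits $b_1,\dots,b_k$, define
\[
\beta_j=\beta_{j-1}+b_j/T_j,\qquad x_j=a(T_j)u(\beta_j)\OO^2.
\]
Then $x_j=u(b_j)a(R)x_{j-1}$ is a child of $x_{j-1}$, and $|\beta_k-\beta_j|\leq\sqrt2/T_j$ for $j\leq k$. We call $\beta_k$ a \emph{node of level $k$} if none of $x_0,\dots,x_k$ lies in $E$. By Lemma \ref{prune}, more than three quarters of the digits extend a node to a node of the next level.

\begin{lemma}\label{branch}
For $B\geq2$, put $c_B=\kappa_0/(2BR(B+3)^2)$. Let $\beta_k$ be a node of level $k$, with $R^k\geq2B$, and suppose that $|\xi-\beta_k|\leq B/T_k$. If $p,q\in\OO$ satisfy $q\neq0$ and $|q\xi-p|<1$, then $|q|>T$, and
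\[
\max\{Y|q\xi-p|^2,\ |q|^2/Y\}\geq c_B\delta\quad\text{whenever }T\leq Y\leq BT_k.
\]
In particular, if $|q|\leq BT_k|q\xi-p|$, then $|q|\,|q\xi-p|\geq c_B\delta$.
\end{lemma}

\begin{proof}
We have $|\xi-\beta_0|\leq(\sqrt2+\frac12)/T<2/T$. If $|q|\leq T$, then $|q\beta_0-p|<3$, contrary to $\beta_0\in S$.

Choose $j\leq k$ with $T_j\leq Y\leq BRT_j$. Then
\[
a(Y)u(\xi)\OO^2=a(Y/T_j)\,u\big(T_j(\xi-\beta_j)\big)\,x_j,\qquad|T_j(\xi-\beta_j)|\leq B+2.
\]
So the nonzero vectors of this lattice have norm at least $\rho/(\sqrt{BR}\,(B+3))$. The squared norm of \eqref{vectors} is at most twice the stated maximum, which proves the inequality. For the last claim take $Y=|q|/|q\xi-p|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\kappa=c_2/2$, and let $\theta\in V$. The roots have measure greater than $1/2$, so there is a $\beta_0$ such that $\beta_0$ and $\beta_0+\theta$ are both roots. At each level, more than three quarters of the digits extend each of the two nodes, so some digit extends both. We obtain nodes $\beta_k$ and $\beta_k+\theta$ of every level. They converge to points $\xi_2$ and $\xi_1=\xi_2+\theta$.

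Let $\xi$ be either limit. Lemma \ref{branch} applies to $\xi$ with $B=2$ and all large $k$. Letting $Y\to\infty$ shows that $q\xi-p\neq0$ for $q\neq0$. The last claim of the lemma then gives \eqref{bad}. Since \eqref{bad} is unchanged by $\xi\mapsto-\xi$, this proves (c). Any such $\xi$ has approximation constant at least $2\kappa\delta$, which proves (a).

For (b), let $0<m\leq\kappa\delta$, and take $\theta$ to be the real scalar $1/m$. The linear forms $\sqrt m\,(q\xi_i-p)$, in a suitable order, have determinant $1$. Put $L_i=|q\xi_i-p|$. We claim that $L_1L_2\geq1$ for all $(p,q)\neq(0,0)$.

If $q=0$, then $L_1L_2=|p|^2\geq1$, with equality at $p=1$. If $q\neq0$, suppose by symmetry that $L_1\leq L_2$. There is nothing to prove unless $L_1<1$, and then \eqref{bad} gives $L_1\geq2\kappa\delta/|q|$. On the other hand $L_1+L_2\geq|q|/m$, so $L_2\geq|q|/(2m)$. Hence $L_1L_2\geq\kappa\delta/m\geq1$.

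The minimum of our pair of forms is therefore exactly $m$. The coordinate forms have minimum $0$, and the proof is complete.
\end{proof}

\section{Imaginary quadratic arithmetic}

Now let $K$ be imaginary quadratic, so that $V=\CC$ and $\delta=\sqrt d$. The forms studied by Conway's method have integer coefficients. In this section we obtain large minima from forms with coefficients in $\OO$.

\subsection{Integral forms}

\begin{thm}\label{dense}
There is an absolute constant $\kappa'>0$ with the following property. For every imaginary quadratic field, each point of $[0,\kappa'\sqrt d]$ is a limit of ratios $\mu_Q/\sqrt{|\Delta|}$, where $Q$ is an anisotropic form with coefficients in $\OO$ whose minimum is attained at $(1,0)$.
\end{thm}

\begin{proof}
Let $0<m\leq\kappa'\delta$, with $\kappa'$ to be chosen, and put $\theta=1/m$. As above, there are two nodes of each level $k$ that differ by $\theta$. We join their descendants to make a closed geodesic. All limits below are taken as $k\to\infty$, with $K$ and $m$ fixed.

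\emph{Joining the branches.} Let $D_j$ be the finite set of lattices attached to the level-$j$ descendants of one of these nodes. If $\nu(\Omega D_j)\leq\eta$ for all $j\geq k$, then Lemma \ref{expand} gives $\nu(\Omega D_k)\leq4^{k-j}\eta$ for all $j\geq k$. This is impossible, since $\Omega D_k$ has interior. So each of the two nodes yields a set $\Omega D_j$ of measure greater than $\eta$. Call these sets $F_1$ and $F_2$. Here $\eta$ is absolute, since $n=2$.

Write each $x\in F_i$ measurably as $\omega_i(x)$ times the lattice of a descendant, with $\omega_i(x)\in\Omega$. Let $L$ be a large absolute constant. For $(k_1,k_2,x)\in SU(2)\times SU(2)\times X$, put $y=k_1a(L^2)k_2x$. By \eqref{gap}, the triples with $x\in F_1$ and $y\in F_2$ have measure at least $\eta^2/2$. For such a triple, let
\[
g=\omega_2(y)^{-1}\,k_1a(L^2)k_2\,\omega_1(x).
\]
Its lower left entry is
\[
g_{21}=L\cdot\big(e_2^{\mathsf T}\omega_2(y)^{-1}k_1e_1\big)\big(e_1^{\mathsf T}k_2\,\omega_1(x)e_1\big)+O(1/L).
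\]
If $k'$ is Haar distributed in $SU(2)$ and $w,w'$ are unit vectors, then $|w^{\mathsf T}k'w'|<t$ with probability $t^2$. Both $(k_1,y)$ and $(k_2,x)$ are distributed by the product measure. So outside a set of triples of measure $\eta^2/8$, both factors in parentheses have absolute value at least $\eta/5$. For $L$ large we get a triple with $|g_{21}|\geq1$ and $\|g\|\leq C_3$.

We have found descendants $\alpha_1,\alpha_2$ of the two nodes, of levels $j_1,j_2\geq k$, with the following property. If $Y_i=T_{j_i}$ and $H_i=a(Y_i)u(\alpha_i)$, then
\[
\gamma=H_2^{-1}gH_1\in SL_2(\OO).
\]
We label the nodes so that $\alpha_1-\alpha_2\to\theta$.

\emph{The axis of $\gamma$.} Put $\ell_\xi(z)=z_1+\xi z_2$. Then $(1,s)H_iz=\sqrt{Y_i}\,\ell_{\alpha_i+s/Y_i}(z)$. Write $\xi=\alpha_1+s/Y_1=\alpha_2+t/Y_2$. It follows that $\ell_\xi\circ\gamma=\lambda\ell_\xi$, with $\lambda=\sqrt{Y_1/Y_2}\,(g_{11}+tg_{21})$, provided that
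\[
s=\frac{g_{12}+tg_{22}}{g_{11}+tg_{21}}=\frac{g_{22}}{g_{21}}-\frac1{g_{21}(g_{11}+tg_{21})}.
\]
On the disk $|s|\leq C_3+1$ we have $t=Y_2\theta(1+o(1))$. So for large $k$ the right side maps this disk continuously into itself, and has a fixed point. This gives $\xi_1$ with
\[
|\xi_1-\alpha_1|\leq\frac{C_3+1}{Y_1},\qquad\ell_{\xi_1}\circ\gamma=\lambda\ell_{\xi_1},\qquad1<|\lambda|\leq2C_3\theta\sqrt{Y_1Y_2}.
\]
The same argument for $\gamma^{-1}$ gives $\xi_2$ with $|\xi_2-\alpha_2|\leq(C_3+1)/Y_2$. Since $\xi_1\neq\xi_2$, the eigenvalue of $\gamma$ on $\ell_{\xi_2}$ is $\lambda^{-1}$.

The form $Q(z)=\det(z,\gamma z)$ has coefficients in $\OO$, and is a multiple of $\ell_{\xi_1}\ell_{\xi_2}$. It is anisotropic, for otherwise $\lambda$ would be a unit of $\OO$ and $|\lambda|=1$.

\emph{The minimum.} For nonzero $z=(-p,q)\in\OO^2$, put $L_i=|q\xi_i-p|$. We show that $L_1L_2\geq1$. Replacing $z$ by $\gamma z$ keeps $L_1L_2$ and divides $L_2/L_1$ by $|\lambda|^2$. So we may assume that
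\[
(2C_3\theta Y_2)^{-1}\leq L_2/L_1\leq2C_3\theta Y_1.
\]
If $q=0$, then $L_1L_2=|p|^2\geq1$. Otherwise we may assume by symmetry that $L_1\leq L_2$, and that $L_1<1$. For large $k$ we have $|\xi_1-\xi_2|\geq\theta/2$, so $L_2\geq\theta|q|/4$. Hence $|q|\leq8C_3Y_1L_1$. Lemma \ref{branch}, with $B=8C_3$, gives $|q|L_1\geq c_B\delta$. So $L_1L_2\geq c_B\delta/(4m)$, which is at least $1$ if we take $\kappa'=c_B/4$.

Equality $L_1L_2=1$ holds at $z=(1,0)$. Therefore $\mu_Q/\sqrt{|\Delta|}=1/|\xi_1-\xi_2|$, and this tends to $m$.
\end{proof}

The \emph{Lagrange spectrum} of \cite{PP10} is the set of approximation constants of points of $\CC\setminus K$, with the $\liminf$ restricted to coprime pairs $p,q$. It is closed, by a theorem of Maucourant \cite{Mau}; see also \cite{PP09}. We can now lengthen the interval $[0,0.033]$ by a factor of order $\sqrt d$.

\begin{corollary}
The Lagrange spectrum of every imaginary quadratic field contains $[0,\kappa'\sqrt d]$.
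\end{corollary}

\begin{proof}
Keep the notation of the last proof. Along pairs with $|q|\to\infty$ and $|q|L_1$ bounded, we have $|q|L_1\sim L_1L_2/|\xi_1-\xi_2|$. Always $L_1L_2\geq1$. The coprime pairs $\gamma^{-j}(1,0)$ have $L_1L_2=1$ and $L_1\to0$ as $j\to\infty$. So $\xi_1$ has constant $1/|\xi_1-\xi_2|$. Now let $k\to\infty$ and use closedness.
\end{proof}

\subsection{The golden ratio}

The constant $\kappa$ is very small. For imaginary quadratic fields of large discriminant, a different construction comes close to the upper bound. Write $\phi=(1+\sqrt5)/2$, and let $x\mapsto x'$ denote conjugation in $\QQ(\sqrt5)$.

\begin{thm}\label{golden}
For every imaginary quadratic field, $h_K\leq\sqrt{d/8}$ and $\MM_K\subset[0,\sqrt{d/8}]$. As $d\to\infty$, there are anisotropic forms $Q$ with coefficients in $\OO$ such that
\[
\mu_Q^2\geq\Big(\frac{\phi}{20}-o(1)\Big)\,d\,|\Delta|.
\]
In particular, $8\leq d/h_K^2\leq12.37$ for all sufficiently large $d$.
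\end{thm}

The upper bound is classical. The lattice $(\ell_1,\ell_2)(\OO^2)\subset\CC^2$ has covolume $d/4$, and Hermite's constant in dimension four is $\sqrt2$. So some nonzero vector has $2|\ell_1\ell_2|\leq|\ell_1|^2+|\ell_2|^2\leq\sqrt{d/2}$. The bound for $h_K$ follows as in Section 1. For the lower bound we need two lemmas.

\begin{lemma}\label{point}
Let $w_0=\phi^{-1}+i\phi^{-1/2}$. If $x,y\in\ZZ[\phi]$ are not both zero, then $|x+w_0y|\,|x'-w_0y'|\geq1$.
\end{lemma}

\begin{proof}
Define integers $e=xx'+yy'$, $f=xx'-yy'$, and $b=(xy'-x'y)/\sqrt5$. Since $|w_0|=1$, the square of the product is
\[
(f/\phi-\sqrt5\,b)^2+e^2/\phi.
\]
This exceeds $1$ if $|e|\geq2$, so suppose $|e|\leq1$. The identity $(xy'+x'y)^2=5b^2+e^2-f^2$ gives $f^2\leq5b^2+e^2$.

If $b=0$, then $|f|\leq|e|$. Now $e$ and $f$ have the same parity and are not both zero, so $|e|=|f|=1$, and the value is $\phi^{-2}+\phi^{-1}=1$. If $|b|=1$, then $|f|\leq2$, and $\sqrt5-2/\phi=1$. If $|b|\geq2$, then $|f|\leq\sqrt5|b|+1$, and $\sqrt5|b|-|f|/\phi\geq2\sqrt5(1-1/\phi)-1/\phi>1$.
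\end{proof}

The second lemma is a case of Duke's theorem \cite{Duke}. We use its adelic form \cite[Theorem 4.6]{ELMV}: along a sequence of homogeneous toral sets in $PGL_2(\QQ)\backslash PGL_2(\Ad)$ with discriminant tending to infinity, every weak-$*$ limit of the uniform measures is a probability measure invariant under $SL_2(\Ad)$.

\begin{lemma}\label{duke}
As $d\to\infty$, there are integers $r>0$, $s$, $t$ with $4rt-5s^2=d$ and
\[
w:=\frac{s\sqrt5+i\sqrt d}{2r}\longrightarrow w_0.
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the lattice of matrices
\[
P=\begin{pmatrix}5s&-2t\\10r&-5s\end{pmatrix},\qquad r,s,t\in\ZZ.
\]
The equation says that $\det P=5d$. When $r>0$, the fixed point of $P$ in the upper half-plane is $w/\sqrt5$. Since $d\equiv0$ or $3$ modulo $4$, there is one solution $P$, with $r=1$ and $s\in\{0,1\}$. Let $\mathbf T\subset PGL_2$ be its centralizer, and choose $g_\infty\in PGL_2(\RR)^+$ carrying $i$ to its fixed point. The toral sets $\mathbf T(\QQ)\backslash\mathbf T(\Ad)g_\infty$ belong to the fields $\QQ(\sqrt{-5d})$, so their discriminants tend to infinity.

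Let $U_f\subset PGL_2(\widehat\ZZ)$ be the subgroup of matrices that are upper triangular modulo $5$. Conjugation by $U_f$ preserves $\Lambda\otimes\widehat\ZZ$. Let $U_\infty\subset PGL_2(\RR)^+$ be the open set carrying $i$ into a given small disk about $w_0/\sqrt5$. Since $\Ad^\times=\QQ^\times\RR_{>0}\widehat\ZZ^\times$, the $SL_2(\Ad)$-translates of $U_\infty U_f$ cover $PGL_2(\QQ)\backslash PGL_2(\Ad)$. So $U_\infty U_f$ has positive measure for every limit measure.

For large $d$ we therefore have $\tau g_\infty=\gamma u_\infty u_f$, with $\tau\in\mathbf T(\Ad)$, $\gamma\in PGL_2(\QQ)$, $u_\infty\in U_\infty$ and $u_f\in U_f$. At the finite places, the rational matrix $\gamma^{-1}P\gamma$ equals $u_fPu_f^{-1}$, so it lies in $\Lambda$. At the real place it fixes $u_\infty i$. Changing its sign if necessary gives the required solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{golden}]
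Take $r,s,t,w$ from Lemma \ref{duke}. No integer $j>1$ divides all of $r,s,t$, since $-d/j^2$ would then be a discriminant. Put $\psi=(s+i\sqrt d)/2$, so that $\OO=\ZZ[\psi]$. Consider the lattice
\[
I=\ZZ[\phi]+\ZZ[\phi]\,w\subset K(\sqrt5).
\]
It is an $\OO$-module of rank two, because $\psi=s\phi'+rw$ and $\psi w=-t+s\phi w$.

Let $z\mapsto z^*$ be the nontrivial automorphism of $K(\sqrt5)$ over $K$, so that $w^*=-\bar w$. On the six pairs from the basis $1,\phi,w,\phi w$, the alternating form $z_1z_2^*-z_1^*z_2$ takes the values
\[
\frac{\sqrt5}{r}\cdot(-r,\ -s,\ -\psi,\ -\bar\psi,\ s,\ t).
\]
These generate $(\sqrt5/r)\OO$. So $I$ has trivial Steinitz class, and is free. In any $\OO$-basis of $I$, the norm $Q(z)=zz^*$ is a binary form over $K$ with
\[
\sqrt{|\Delta|}=\frac{\sqrt5}{r}=\frac{2\sqrt5\,\operatorname{Im}w}{\sqrt d}.
\]

For $z=x+wy$ with $x,y\in\ZZ[\phi]$, we have $|Q(z)|=|x+wy|\,|x'-wy'|$. As $w\to w_0$, the norm $|x+wy|$ on $\RR^2$ tends uniformly, in ratio, to the norm $|x+w_0y|$. Lemma \ref{point} thus gives $\mu_Q\geq1-o(1)$. Since $(\operatorname{Im}w_0)^2=1/\phi$, we find
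\[
\mu_Q^2/|\Delta|\geq(\phi/20-o(1))\,d.
\]
Scaling $Q$ makes its coefficients integral and leaves this ratio unchanged. Finally, a root of $Q$ has approximation constant at least $\mu_Q/\sqrt{|\Delta|}$, and $20/\phi<12.37$.
\end{proof}

\section{Conclusion}

A Coxeter group makes the neighborhood of every vertex look the same, and this lets one bound a minimum by inspecting a single riverbend. General rings of integers have no such symmetry. What they share is a volume formula and a spectral gap. These are enough to determine the Markoff spectrum up to a bounded factor.

They do not give exact constants. Table \ref{known} compares Theorem \ref{golden} with the known values for the Euclidean fields. Its two bounds on $h_K$ differ by a factor less than $1.25$. The threshold for $d$ is ineffective, because Duke's theorem relies on Siegel's bound for class numbers. The constants $\kappa$ and $\kappa'$ are effective.

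\begin{table}[htbp]
\centering
\caption{Hurwitz constants of imaginary quadratic fields. The first five values are classical, as listed in \cite{Hines}.}
\label{known}
\begin{tabular}{lcc}
$d$ & $h_K$ & $d/h_K^2$\\
\midrule
$3$ & $13^{-1/4}$ & $10.81\ldots$\\
$4$ & $1/\sqrt3$ & $12$\\
$7$ & $8^{-1/4}$ & $19.79\ldots$\\
$8$ & $1/\sqrt2$ & $16$\\
$11$ & $2/\sqrt5$ & $13.75$\\
all large $d$ & & between $8$ and $12.37$\\
\bottomrule
\end{tabular}
\end{table}

We have not supplied the general theory of arithmetic flags requested in \cite{MSW}; our results concern minima only. We also leave two questions open.
\begin{enumerate}
\item Does $d/h_K^2$ converge as $K$ ranges over imaginary quadratic fields, or at least within congruence classes of $d$?
\item When $\OO$ has infinitely many units, does the Lagrange spectrum also contain an interval $[0,\kappa\delta]$?
\end{enumerate}
For the second question, one can still join two branches of the tree. But the resulting element of $SL_2(\OO)$ may translate by different amounts at the different places of $K$, and this difference would have to be controlled.

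\end{document}
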